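# Van der Waerden numbers with $r$ colours are at least $\exp(k^{r/2-o(1)})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W(k;r)$ be the least $N$ such that every $r$-colouring of $[N]$ contains a monochromatic $k$-term arithmetic progression. For every fixed $r\ge3$ we prove $W(k;r)\ge\exp(k^{r/2-o(1)})$. Earlier lower bounds for fixed $r$ have the form $\exp(k^{1+o(1)})$. With $\log k$ colours we obtain $\exp(k^{c\log k})$, and we show that intervals of this length contain sets of density $1-o(1)$ with no $k$-term progression. For two colours we prove $W(k;2)\ge k^{(1/8-o(1))k}$. Our colourings are periodic, so they also give superexponentially small bounds for the multiplicity problem of Lu and Peng.

## 1. Introduction

A *$k$-AP* in $\mathbb Z$ or $\mathbb Z_N$ is a sequence $a,a+d,\dots,a+(k-1)d$ with $d\neq0$. Logarithms are natural unless a base is shown.

Lu and Peng [LP] studied $m_k([n])$ and $m_k(\mathbb Z_n)$, the least proportion of monochromatic $k$-term progressions in a 2-colouring (their count includes $d=0$). For $k=4,5$ they beat the random value $2^{1-k}$ by constant factors, by repeating good colourings of small cyclic groups. For general $k$, their method leads to the basic question of the subject: how large a cyclic group, or interval, can be coloured with no monochromatic $k$-AP?

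### Previous results

* The local lemma gives $W(k;r)\ge r^{k-1}/(4k)$ [EL]. Hunter [Hu] improved the base of the exponential for $r\geq5$. The general upper bound of Gowers [Go] is a tower of bounded height.
* Campos, Fox and Schildkraut [CFS], extending Berlekamp [Ber], proved $W(k;2)\ge(1-o(1))k2^{k-1}$. Erdős offered \$500 for deciding whether $W(k;2)^{1/k}\to\infty$; see [CFS, FH].
* Fox and Hunter [FH] proved $W(k;3)>2^{k(\log^*k)/4}$ for large $k$. They also proved $W(k;r)\ge r^{(1-\varepsilon)k\log k}$ for $k\ge k_0(\varepsilon)$ and $r\ge(\log k)^{3/\varepsilon}$.
* A digit construction of Erdős and Turán gives $k$-AP-free subsets of $[n]$ of density $1-o(1)$ when $\log n=o(k\log k)$; see [FH, §2]. Fox and Hunter identify the following bottleneck: for $r\le k^{O(1)}$, they know no $k$-AP-free set of density $1/r$ in an interval of length $r^{(1+\Omega(1))k\log k}$.
* I also recall a 2026 manuscript of OpenAI [OA] announcing $W(k;r)>k^{ck\lfloor\log_2r\rfloor}$ for all $r\ge2$ and large $k$, with $c=10^{-5}$. I cite it from memory and have not been able to verify the reference. No proof below depends on it.

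For fixed $r$, all of these lower bounds are $\exp(O_r(k\log k))$.

### New results

**Theorem 1.** There is an absolute constant $A$ such that, whenever $r,k\ge3$ and $k/\log k\ge A^r$,
$$W(k;r)>\exp\left(k\Big(\frac{k}{A^r\log k}\Big)^{(r-2)/2}\right).$$
In particular, there is an absolute $c>0$ such that $W(k;r)\ge\exp\big(k^{c\min(r,\log k)}\big)$ for all $r\ge3$ and all large $k$.

For example, $W(k;3)\ge\exp(ck^{3/2}/\sqrt{\log k})$, and $W(k;5)$ grows faster than $C^{k^2}$ for every $C$.

The next theorem removes the bottleneck described by Fox and Hunter.

**Theorem 2.** For all large $k$ and every $n\le\exp\big(k^{(\log_2k)/200}\big)$, there is a subset of $[n]$ of size at least $(1-k^{-1/25})n$ with no $k$-AP.

Thus Szemerédi's theorem admits no bound of the form $\exp(k^{O(1)})$, even at density $0.99$.

**Theorem 3.** There are $N\ge k^{(1/8-o(1))k}$ and a 2-colouring of $\mathbb Z_N$ with no monochromatic $k$-AP. Hence $W(k;2)\ge k^{(1/8-o(1))k}$.

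This gives a self-contained affirmative answer to Erdős's question. In view of [OA], I make no priority claim for that qualitative conclusion.

**Corollary 4.**

(a) Let $W_{\rm can}(k)$ be the least $N$ such that every colouring of $[N]$ has a monochromatic or rainbow $k$-AP. Then $W_{\rm can}(k)\ge\exp(k^{c\log k})$ for large $k$.

(b) Both $\limsup_n m_k([n])$ and $\liminf_n m_k(\mathbb Z_n)$ are at most $k^{-(1/8-o(1))k}$.

The previous bound in (a) was $k^{(1-o(1))k\log k}$ [FH].

*Proof.* For (a), use $W_{\rm can}(k)\ge W(k;k-1)$ and Theorem 1. For (b), repeat the colouring of Theorem 3 periodically, as in [LP]. Every monochromatic progression then has difference divisible by $N$. Such progressions have proportion $1/N+o(1)$ in $[n]$, and proportion $1/N$ in $\mathbb Z_n$ when $N\mid n$. ∎

### Method and credit

Represent an integer by a vector $y$ of $D$ residues of size about $q$. Following Behrend [Beh], the map $y\mapsto\|y\|^2$ compresses about $q^D$ integers into an interval of length $Dq^2$. If $y$ moves along a nonconstant polynomial of degree $s$, then $\|y\|^2$ is a nonconstant polynomial of degree $2s$. Rankin [Ra] iterated this step. The obstacle is that residues wrap around, and the classical remedy loses a factor exponential in $D$ in the density.

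We construct an auxiliary colouring with the following property: every polynomial progression either sees all auxiliary colours, or its residue vector is exactly polynomial along its whole length. We can take $D\approx\sqrt{k/\log k}\,/s^4$. The length $k$ is preserved and the dependence on $s$ is polynomial, so the step can be iterated $\Omega(\log k)$ times. Each iteration costs one colour and multiplies $\log N$ by about $D$.

Dilating by a least common multiple to control wrap-around appears in [FH]. Using an auxiliary colouring to forbid colours follows [BCT, Hu, FH]; see also [Ki]. As I recall it, [OA] proves a dichotomy of the above kind for linear progressions, using such a dilation, a mesh refined near the wrap-around point, pattern counting and the local lemma. It then applies sparse random flips indexed by a squared norm. I credit those ideas to it.

The main new ingredients here are the dichotomy for polynomial progressions of growing degree, in dimension nearly $\sqrt k$, and its iteration. The random linear terms in Section 5 are used to reach the constant $1/8$.

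## 2. Conventions and standard tools

Throughout, $k$ exceeds a large absolute constant and $I=\{0,\dots,k-1\}$. A *progression of degree at most $s$* is a map $P:I\to\mathbb Z$ given by a real polynomial of degree at most $s$. We use four standard facts.

**Local lemma** [EL]. Consider finitely many events, each determined by a specified nonempty set of at most $k$ variables from an independent family. Suppose that, for each variable, the events involving it have total probability at most $1/(4k)$. Then with positive probability no event occurs. This is the asymmetric local lemma with weights $x_E=2\Pr(E)$.

**Hoeffding's inequality** [Ho]. Let $Z=\sum_j m_jZ_j$, where the $Z_j\in\{0,1\}$ are independent, $0\le m_j\le\mu$ and $\sum_j m_j=k$. Then
$$\Pr(Z\le\mathbb EZ-\varepsilon k)\le\exp(-2\varepsilon^2k/\mu).$$

**Sign patterns.** A list of $M\ge1$ affine functions on $\mathbb R^d$ has at most $(3M)^d$ sign vectors in $\{-,0,+\}^M$. Indeed, the maximum number $f(M,d)$ satisfies $f(M,d)\le f(M-1,d)+2f(M-1,d-1)$, so it is at most $(2M+1)^d$.

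**Primes.** For large $x$, there are at most $2x/\log x$ primes up to $x$, and at least $\sqrt x$ primes in $(x/2,x]$.

## 3. One level of the construction

Fix integers $D\ge1$ and $1\le s<k$, a real number $q>k$, and distinct primes $q_1,\dots,q_D\in(k,q]$. Put
$$N=q_1\cdots q_D,\qquad H=\sqrt{k\log k},\qquad L=\log k+\log\log q .$$
In this section all progressions have degree at most $s$, and all implied constants are absolute.

### 3.1 Coordinates and cells

Define
$$\Delta_0=k^{s^2},\qquad \lambda=\prod_{\ell\le H,\ \ell\text{ prime}}\ell^{\lfloor\log_\ell\Delta_0\rfloor},\qquad B=2\Delta_0,\qquad \Lambda=B\lambda .$$
Every positive integer at most $\Delta_0$ whose prime factors are all at most $H$ divides $\lambda$. Also
$$\log\lambda\le \frac{2H}{\log H}\,s^2\log k\le4s^2H .$$
All prime factors of $\Lambda$ are at most $k$, so $\gcd(\Lambda,N)=1$.

For $n\in\mathbb Z$ and $1\le i\le D$, set
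$$X_i(n)=\frac{\Lambda n+1/2}{q_i},\qquad y_i(n)=\Lambda n\bmod q_i\in\{0,\dots,q_i-1\},\qquad \beta_i(n)=\lfloor X_i(n)\rfloor\bmod B .$$
Write $y=(y_i)_i$ and $\beta=(\beta_i)_i$. By the Chinese remainder theorem,
$$y(n)=y(n')\iff n\equiv n'\pmod N. \tag{1}$$
The fractional part of $X_i(n)$ is
$$v_i(n)=\frac{y_i(n)+1/2}{q_i}\in\Big[\frac1{2q},\,1-\frac1{2q}\Big].$$

Let $K=4k^{s+1}$ and $g(v)=\log v-\log(1-v)$, and define
$$\Gamma=\{0\}\cup\Big\{v\in\Big[\frac1{2q},1-\frac1{2q}\Big]:Kg(v)\in\mathbb Z\Big\},\qquad J=|\Gamma| .$$
Then $J\le2K\log(2q)+2$, so $\log J=O(sL)$.

Call the elements of $\mathbb Z+\Gamma$ *cut points*. They divide the circle $\mathbb R/\Lambda\mathbb Z$ into arcs, each closed on the left and open on the right. The *cell* of $n$ is the $D$-tuple of arcs containing $X_1(n),\dots,X_D(n)$ modulo $\Lambda$. It depends only on $n\bmod N$. It determines each $\lfloor X_i(n)\rfloor\bmod\Lambda$, and hence it determines $\beta(n)$.

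If $n$ and $n'$ have the same cell, then for each $i$,
$$|v_i(n')-v_i(n)|\le\frac2K\min\{v_i(n),\,1-v_i(n)\}. \tag{2}$$
To see this, write $v,v'$ for the two fractional parts. They lie in one arc, so $|g(v)-g(v')|<1/K$. Both $\log v$ and $-\log(1-v)$ are increasing, so each changes by less than $1/K$ between $v$ and $v'$. Now use $|e^u-1|\le2|u|$ for $|u|\le1$.

The *word* of a progression $P$ is the sequence of cells of $P(0),\dots,P(k-1)$. Call $P$ *recurrent* if some cell occurs at least $s+1$ times in its word.

### 3.2 The structure of recurrent progressions

**Lemma 5.** Let $P$ be recurrent. There are $t_0\in I$ and a positive integer $\Delta\le\Delta_0$, with all prime factors less than $k$, such that for each $i$ we can write
$$X_i(P(t))=\Lambda G_i(t)+b_i+V_i(t)\qquad(t\in I). \tag{3}$$
Here $b_i\in\{0,\dots,\Lambda-1\}$, the real polynomials $G_i,V_i$ have degree at most $s$, and
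$$\Delta G_i\in\mathbb Z[t],\qquad G_i(t_0)\in\mathbb Z,\qquad 0<V_i(t)<1\quad\text{for all }t\in I .$$

*Proof.* Suppose one cell occurs at distinct times $t_0,\dots,t_s$. Let
$$E_j(t)=\prod_{j'\ne j}\frac{t-t_{j'}}{t_j-t_{j'}},\qquad \Delta=\prod_{j<j'}|t_j-t_{j'}| .$$
Then $\Delta\le k^{s(s+1)/2}\le\Delta_0$, its prime factors are less than $k$, and $\Delta E_j\in\mathbb Z[t]$. Moreover $\sum_jE_j=1$, and
$$\sum_j|E_j(t)|\le(s+1)k^s\le k^{s+1}\qquad(t\in I).$$

Since the cells agree, we have
$$X_i(P(t_j))=\Lambda m_{ij}+b_i+v_{ij},$$
where $m_{ij}\in\mathbb Z$, $v_{ij}=v_i(P(t_j))$, and $b_i\in\{0,\dots,\Lambda-1\}$ does not depend on $j$. Put $G_i=\sum_jm_{ij}E_j$ and $V_i=\sum_jv_{ij}E_j$. The function $X_i(P(t))$ is a polynomial of degree at most $s$, so Lagrange interpolation gives (3). The assertions about $G_i$ are immediate.

Finally, (2) gives, for $t\in I$,
$$|V_i(t)-v_{i0}|\le k^{s+1}\cdot\frac2K\min\{v_{i0},1-v_{i0}\}=\frac12\min\{v_{i0},1-v_{i0}\}.$$
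Hence $0<V_i(t)<1$. ∎

**Lemma 6.** Every progression $P$ has at least one of the following types.

* **Type I.** No cell occurs more than $s$ times in the word of $P$.
* **Type II.** $P$ is recurrent, and $\beta\circ P$ takes no value more than $2sk/H$ times.
* **Type III.** $P$ is recurrent, $\beta\circ P$ is constant, and each $y_i\circ P$ is a progression of degree at most $s$.

*Proof.* Suppose $P$ is recurrent, and apply Lemma 5.

First suppose that $\lambda G_i\in\mathbb Z[t]$ for every $i$. Then $\Lambda G_i(t)\in B\mathbb Z$ for all $t\in I$. By (3), we have $\beta_i(P(t))=b_i\bmod B$ and $v_i(P(t))=V_i(t)$. Therefore $y_i(P(t))=q_iV_i(t)-1/2$, and $P$ has type III.

Otherwise, fix $i$ such that $S=\lambda G_i\notin\mathbb Z[t]$. Let $h>1$ be the least positive integer for which $T=hS$ lies in $\mathbb Z[t]$. Write $\Delta=\Delta'\Delta''$, where the prime factors of $\Delta'$ are at most $H$ and those of $\Delta''$ exceed $H$. Since $\Delta'\mid\lambda$, we have $\Delta''S\in\mathbb Z[t]$, and so $h\mid\Delta''$. Choose a prime $\ell\mid h$. Then $H<\ell<k$.

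By the minimality of $h$, the reduction of $T$ in $\mathbb F_\ell[t]$ is nonzero. It vanishes at $t_0$, because $S(t_0)\in\mathbb Z$. It is therefore a nonconstant polynomial of degree at most $s$, and it takes each value at most $s$ times on $\mathbb F_\ell$.

Suppose that $\beta_i(P(t))=\beta_i(P(t'))$. Then
$$X_i(P(t))-X_i(P(t'))=B\big(S(t)-S(t')\big)+V_i(t)-V_i(t')$$
is at distance less than $1$ from $B\mathbb Z$. So $S(t)-S(t')$ is at distance less than $2/B=1/\Delta_0\le1/h$ from $\mathbb Z$. As it belongs to $h^{-1}\mathbb Z$, it is an integer. It follows that $T(t)\equiv T(t')\pmod\ell$.

Thus each value of $\beta\circ P$ occurs in at most $s$ residue classes of $t$ modulo $\ell$. It therefore occurs at most $s\lceil k/\ell\rceil\le2sk/H$ times, and $P$ has type II. ∎

### 3.3 Counting words

The point of the second estimate below is that it does not involve $\lambda$.

**Lemma 7.** There is an absolute constant $C_1\geq 1$ with the following properties.

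(a) The number of words of progressions is at most $\exp\big(C_1Ds^3(H+L)\big)$.

(b) The number of words of recurrent progressions that contain a given cell is at most $\exp(C_1Ds^3L)$.

*Proof.* (a) Fix $i$, and reduce the coefficients of the polynomial $X_i(P(t))$ modulo $\Lambda$ into $[0,\Lambda)$. The resulting polynomial $f$ visits the same arcs, and $0\le f(t)<\Lambda k^{s+1}$ on $I$.

Its sequence of arcs is determined by the signs of $f(t)-\gamma$, where $t\in I$ and $\gamma$ is a cut point in $[0,\Lambda k^{s+1})$. These are $\Lambda k^{s+2}J$ affine functions of the $s+1$ coefficients of $f$. Taking all coordinates together, there are at most
$$(3\Lambda k^{s+2}J)^{(s+1)D}$$
words. The bounds on $\log\lambda$ and $\log J$ give (a).

(b) Use the representation (3). Choose a time $t_*$ at which the given cell occurs, and choose $\Delta$. There are at most $k\Delta_0$ choices. Then, for each $i$, make the following three choices.

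1. Choose $G_i$ modulo $\mathbb Z[t]$, in at most $\Delta_0^{s+1}$ ways. This determines $\Lambda G_i(t)$ modulo $\Lambda$ for all $t\in I$.
2. Choose $b_i$. The given cell determines $\lfloor X_i(P(t_*))\rfloor$ modulo $\Lambda$. Since $0<V_i(t_*)<1$, equation (3) confines $b_i$ modulo $\Lambda$ to a known open interval of length $2$. So there are at most two choices.
3. Choose the sequence of arcs. We now know numbers $a_t$ with $X_i(P(t))\equiv a_t+V_i(t)\pmod\Lambda$. Each interval $(a_t,a_t+1)$ contains at most $J$ cut points. So the arcs are determined by the signs of at most $kJ$ affine functions of the coefficients of $V_i$, and there are at most $(3kJ)^{s+1}$ choices.

The total is at most
$$k\Delta_0\big(2\Delta_0^{s+1}(3kJ)^{s+1}\big)^D=\exp(O(Ds^3L)).\qquad∎$$

### 3.4 The auxiliary colouring

Put $c_0=1/(10C_1)$.

**Proposition 8.** Let $R\ge2$ be an integer and let $0<\varepsilon\le1/R$. Suppose that
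$$Ds^4L\le c_0\varepsilon^2H. \tag{4}$$
Then there is a map $\varphi:\mathbb Z\to[R]$, with $\varphi(n)$ depending only on the cell of $n$, such that along every progression of type I or II each colour occurs at least $(1/R-\varepsilon)k$ times.

*Proof.* Put $u=\varepsilon^2H/s$. Condition (4) implies that $L\le H$, that $R\le1/\varepsilon\le k$, and that $u\ge10\log k$.

Colour the cells independently and uniformly. For each word of a progression of type I or II, consider the event that some colour occurs fewer than $(1/R-\varepsilon)k$ times along it. Each event involves at most $k$ cells.

For a word of type I, Hoeffding's inequality bounds the probability by $R\exp(-2\varepsilon^2k/s)$. By Lemma 7(a) and (4), the logarithm of the number of words is at most
$$2C_1Ds^3H\le\frac{2C_1c_0\varepsilon^2H^2}{sL}\le\frac{\varepsilon^2k}{s}.$$
So all type I events together have total probability at most $R\exp(-\varepsilon^2k/s)\le Re^{-u}$.

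In a word of type II, each cell occurs at most $2sk/H$ times, because the cell determines $\beta$. The event therefore has probability at most $Re^{-u}$. By Lemma 7(b) and (4), a given cell lies in at most $e^{u/2}$ such words.

Thus the events involving a given cell have total probability at most
$$2Re^{-u/2}\le2k^{-4}\le\frac1{4k}.$$
The local lemma completes the proof. ∎

## 4. Iteration: proofs of Theorems 1 and 2

Say that a family of maps into $[R]$ *catches* a progression if at least one of the maps takes all $R$ values on it.

**Lemma 9.** Let $R\ge2$, $s\ge1$, $1\le D\le k$ and $M\ge k^{12}$ be integers with
$$Ds^4(\log k+\log\log M)\le\frac{c_0H}{4R^2}. \tag{5}$$
Suppose a family of $a$ maps $\{0,\dots,M-1\}\to[R]$ catches every nonconstant progression of degree at most $2s$ with values in $[0,M)$.

Then there are an integer $N$ with $M^{D/4}\le N\le M^D$ and a family of $a+1$ maps $\mathbb Z\to[R]$, each $N$-periodic, that catches every progression of degree at most $s$ which is nonconstant modulo $N$.

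*Proof.* Condition (5) implies $2s<k$. Put $q=M^{1/3}\ge k^4$, and choose distinct primes $q_1,\dots,q_D\in(q/2,q]$. Since $q/2\ge M^{1/4}>k$, their product $N$ lies in the stated range, and Section 3 applies.

Let $\varphi$ be given by Proposition 8 with $\varepsilon=1/(2R)$. Define
$$z(n)=\sum_{i=1}^Dy_i(n)^2,\qquad\text{so that}\qquad0\le z(n)<Dq^2\le M .$$
The new family consists of $\varphi$ and the maps $\psi\circ z$, for $\psi$ in the old family. All these maps are $N$-periodic.

Let $P$ have degree at most $s$ and be nonconstant modulo $N$. If $P$ has type I or II, then $\varphi$ takes all $R$ values on it.

If $P$ has type III, then each $y_i\circ P$ is given by a real polynomial of degree at most $s$. By (1), at least one of these is nonconstant. Leading terms cannot cancel in a sum of squares of real polynomials, so $z\circ P$ is given by a polynomial whose degree lies between $2$ and $2s$. Since $2s<k$, it is nonconstant on $I$. The old family catches $z\circ P$, so the new family catches $P$. ∎

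**Proposition 10.** There is an absolute constant $C$ with the following property. Let $k\ge3$, $m\ge1$ and $R\ge2$ be integers such that
$$F:=\frac{\sqrt{k/\log k}}{C\,R^3\,32^m}\ge1 .$$
Then there are $N\ge\exp(kF^m)$ and a family of $m+1$ maps $\mathbb Z_N\to[R]$ that catches every $k$-AP in $\mathbb Z_N$.

*Proof.* Take $C\ge516/c_0$, large enough that $F\ge1$ forces $k$ to be large.

*The starting map.* Put $\sigma=2^m$, $u=k/(R4^m)$ and $M_0=\lfloor e^{u/4}\rfloor$. From $F\ge1$ we get $u\ge\sqrt k$ and $R,\sigma<k$. Hence
$$M_0\ge\max(k^{12},e^{u/8}),\qquad \log M_0\le k .$$
There are at most $M_0^{\sigma+1}\le e^{\sigma u/2}$ progressions of degree at most $\sigma$ with values in $[0,M_0)$. Each nonconstant one takes at least $k/\sigma$ distinct values. A uniformly random map into $[R]$ misses some colour on it with probability at most
$$R(1-1/R)^{k/\sigma}\le Re^{-\sigma u}.$$
Since $Re^{-\sigma u/2}<1$, a single map catches all these nonconstant progressions.

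*The iteration.* Put $D=\lceil128RF\rceil$, so that $4\le D\le129RF\le k$. For $j=0,\dots,m-1$ in turn, apply Lemma 9 with $M=M_j$ and $s=2^{m-1-j}$, and call the resulting modulus $M_{j+1}$. A nonconstant progression with values in $[0,M_{j+1})$ is nonconstant modulo $M_{j+1}$. So each family produced, restricted to this interval, is a valid input for the next step.

It remains to check the numerical hypotheses. Inductively, $M_j\ge k^{12}$ and $\log M_j\le k^{j+1}$. For $j\le m-1$ this gives
$$\log k+\log\log M_j\le(m+1)\log k\le2^m\log k .$$
The left side of (5) is therefore at most
$$129RF\cdot16^m\cdot2^m\log k=\frac{129H}{CR^2}\le\frac{c_0H}{4R^2},$$
as required.

The last step has $s=1$. It gives $m+1$ maps that catch every $k$-AP in $\mathbb Z_N$, where $N=M_m$. Finally,
$$\log N\ge(D/4)^m\log M_0\ge(32RF)^m\frac{k}{8R4^m}=kF^m(8R)^{m-1}\ge kF^m.\qquad∎$$

**Proof of Theorem 1.** Choose $A\geq2$ so that $(Cr^332^{r-2})^2\le A^r$ for all $r\ge3$. Apply Proposition 10 with $R=r$ and $m=r-2$. Then
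$$F\ge\Big(\frac{k}{A^r\log k}\Big)^{1/2}\ge1,$$
and we obtain $r-1$ maps $\varphi_1,\dots,\varphi_{r-1}:\mathbb Z_N\to[r]$. Give each $n\in\mathbb Z_N$ any colour in the nonempty set
$$[r]\setminus\{\varphi_1(n),\dots,\varphi_{r-1}(n)\}.$$
If a $k$-AP were monochromatic in colour $a$, then no $\varphi_j$ would take the value $a$ on it. This is impossible, because the family catches it. A $k$-AP in $[N]$ reduces to a $k$-AP in $\mathbb Z_N$, so
$$W(k;r)>N\ge\exp(kF^{r-2}).$$
This proves the first assertion.

For the second, apply the first with $r'=\min\big(r,\lfloor\log k/(4\log A)\rfloor\big)$ colours. For large $k$ we have $r'\ge3$ and $A^{r'}\log k\le\sqrt k$. Hence $\log W(k;r)\ge\log W(k;r')\ge k^{r'/4}$. ∎

**Proof of Theorem 2.** Apply Proposition 10 with $R=\lfloor k^{1/20}\rfloor$ and $m=\lfloor(\log_2k)/25\rfloor$. Since $R^332^m\le k^{7/20}$, we have $F\ge k^{1/8}$ for large $k$. Therefore
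$$\log N\ge k^{1+m/8}\ge k^{(\log_2k)/200}.$$

Let $n\le N$. For each of the $m+1$ maps, choose a value that it takes at most $n/R$ times on $[n]$, and delete the points where it takes that value. Every $k$-AP in $[n]$ contains a deleted point. The number of deleted points is at most $(m+1)n/R\le k^{-1/25}n$ for large $k$. ∎

## 5. Two colours: proof of Theorem 3

Fix $0<\varepsilon<1/20$, and let $k$ be large in terms of $\varepsilon$. We use Section 3 with
$$s=1,\qquad D=\Big\lfloor\frac{c_0\varepsilon^2H}{2\log k}\Big\rfloor,\qquad q=\big\lfloor k^{(1/8-\varepsilon)k/D}\big\rfloor,$$
and with distinct primes $q_i\in(q/2,q]$. Then
$$\log q=\Theta_\varepsilon\big(k^{1/2}(\log k)^{3/2}\big),\qquad L\le2\log k,$$
and
$$k^{(1/8-2\varepsilon)k}\le N\le q^D\le k^{(1/8-\varepsilon)k}.$$
Condition (4) holds. Let $\varphi$ be given by Proposition 8 with $R=2$, and call its colours $0$ and $1$.

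Represent the $k$-APs of $\mathbb Z_N$ as $P(t)=a+td$, with $0\le a<N$ and $0<d<N$. There are fewer than $N^2$ of them. Every prime factor of $N$ exceeds $k$, so the terms of each are distinct modulo $N$. By (1), they have distinct vectors $y$.

### Step 1: assigning keys

For each possible value $b$ of $\beta$, choose $w_b\in\{0,\dots,q-1\}^D$ independently and uniformly. Put
$$\tilde z(n)=\|y(n)\|^2+\langle w_{\beta(n)},y(n)\rangle\in[0,2Dq^2).$$
The *key* $\kappa(n)$ is the pair consisting of the cell of $n$ and the integer $\tilde z(n)$. It depends only on $n\bmod N$.

**Claim.** The vectors $w_b$ can be chosen so that, in each $k$-AP of type I or II, at most $\varepsilon k$ terms share their key with another term.

*Proof.* In type I the cells are already distinct. Fix a $k$-AP of type II. Call $b$ *bad* if two terms with $\beta=b$ have the same value of $\tilde z$.

For a given pair of terms, this equality is a nontrivial linear equation in $w_b$, so it has probability at most $1/q$. Thus $b$ is bad with probability at most $k^2/q$, independently for different $b$. At most $k$ values of $b$ occur. The probability that at least $3D$ of them are bad is therefore at most
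$$(k^3/q)^{3D}<q^{-2D}\le N^{-2},$$
where we used $q>k^9$.

By a union bound, we can choose the vectors so that every type II progression has fewer than $3D$ bad values. Terms with equal keys have equal $\beta$, and each value of $\beta$ occurs at most $2k/H$ times. So at most $6Dk/H\le\varepsilon k$ terms share a key. ∎

Fix such a choice of the vectors $w_b$.

### Step 2: random flips

Put $p=k^{-1/2}(\log k)^2$. Assign independent bits $\xi$ to the keys, each equal to $1$ with probability $p$. Colour $\mathbb Z_N$ by
$$\chi(n)=\varphi(n)+\xi(\kappa(n))\pmod2 .$$
We apply the local lemma to these bits.

*Types I and II.* For each such $k$-AP, take the event that it is monochromatic. By Proposition 8 and the Claim, making it monochromatic in a specified colour requires at least $(1/2-2\varepsilon)k$ specified, distinct bits to equal $1$. All these events together have total probability at most
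$$2N^2p^{(1/2-2\varepsilon)k}\le k^{(1/4-2\varepsilon)k}\,k^{-(1/4-\varepsilon-o(1))k}\le\frac1{8k}.$$

*Type III.* Whether a progression is monochromatic depends only on its sequence of keys and their bits. So we take one event for each sequence of keys that arises from a $k$-AP of type III.

Along such a progression, $\beta$ is constant and $y$ is a nonconstant affine function of $t$. Hence $\tilde z$ is a polynomial in $t$ of degree exactly $2$, and at least $k/2$ distinct keys occur. Each key gives a specified colour with probability at most $1-p$. The event therefore has probability at most
$$2e^{-pk/2}=2\exp\big(-\tfrac12k^{1/2}(\log k)^2\big).$$

The sequence of keys is determined by the word and the first three values of $\tilde z$. By Lemma 7(b), the number of these sequences containing a given key is at most
$$\exp(C_1DL)\,(2Dq^2)^3=\exp\big(O_\varepsilon(k^{1/2}(\log k)^{3/2})\big).$$
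So the type III events involving a given key have total probability at most $1/(8k)$ for large $k$.

Altogether, the events involving any one bit have total probability at most $1/(4k)$. By the local lemma, some choice of the bits leaves no monochromatic $k$-AP in $\mathbb Z_N$. Since $N\ge k^{(1/8-2\varepsilon)k}$ and $\varepsilon$ was arbitrary, Theorem 3 follows. ∎

## 6. What remains open

Each level of the iteration uses one more colour, so this argument does not take $W(k;2)$ beyond $k^{O(k)}$. In particular, it does not decide Graham's conjecture that $W(k;2)\le2^{k^2}$, although it rules out every bound $C^{k^2}$ for five or more colours.

It also remains open whether $\log W(k;r)$ is bounded by a polynomial in $k$ for each fixed $r$. By Theorem 1, such a polynomial would have degree at least $r/2$.

## References

[Beh] F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, *Proc. Nat. Acad. Sci. USA* 32 (1946), 331–332.

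[Ber] E. R. Berlekamp, A construction for partitions which avoid long arithmetic progressions, *Canad. Math. Bull.* 11 (1968), 409–414.

[BCT] T. Blankenship, J. Cummings and V. Taranchuk, A new lower bound for van der Waerden numbers, *European J. Combin.* 69 (2018), 163–168.

[CFS] M. Campos, J. Fox and C. Schildkraut, A new lower bound for two-color van der Waerden numbers, arXiv:2608.20824.

[EL] P. Erdős and L. Lovász, Problems and results on 3-chromatic hypergraphs and some related questions, in *Infinite and Finite Sets*, North-Holland, 1975, 609–627.

[FH] J. Fox and Z. Hunter, Three-color van der Waerden numbers grow super-exponentially, arXiv:2606.02541.

[Go] W. T. Gowers, A new proof of Szemerédi's theorem, *Geom. Funct. Anal.* 11 (2001), 465–588.

[Ho] W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963), 13–30.

[Hu] Z. Hunter, Lower bounds for multicolor van der Waerden numbers, *Israel J. Math.* (2025).

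[Ki] S. Kim, Polychromatic blocks and explicit lower bounds for multicolour van der Waerden numbers, arXiv:2610.32000.

[LP] L. Lu and X. Peng, Monochromatic 4-term arithmetic progressions in 2-colorings of $\mathbb Z_n$, arXiv:1107.2888.

[OA] OpenAI, Quantitative superexponential bounds for van der Waerden numbers, manuscript, 2026. Cited from memory; not verified.

[Ra] R. A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, *Proc. Roy. Soc. Edinburgh Sect. A* 65 (1960/61), 332–344.
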